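\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\on}{\overline{n}}
\newcommand{\oN}{\overline{N}}

\begin{document}

\title[Strong Arithmetic Means in Higher Dimensions]{On Zygmund's theorem for strong arithmetic means in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42B08, 42B25, 42A24}
\keywords{Multiple Fourier series, strong arithmetic means, Bochner--Riesz means, Calder\'on--Zygmund decomposition, weak $L^1$}

\begin{abstract}
We prove Zygmund's theorem on strong arithmetic means on $\T^d$, $d\ge2$, for balls and for rectangles, with exponential means and along the full sequence. For balls it holds for every integrable function at the critical Bochner--Riesz index. For rectangles it holds on $L\log^{d-1}L$, and on no larger Orlicz class, with growth $\exp(t^\gamma)$ for every $\gamma<2/(2d-1)$. When $d=2$ this exceeds the growth $\exp(\sqrt t)$ that had been conjectured to be optimal.
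\end{abstract}

\maketitle

\section{Introduction}

Write $\T=\R/\mathbb{Z}$ and $e(t)=e^{2\pi it}$. The partial sums and the Carleson maximal function of $f\in L^1(\T)$ are
\[
S_nf(x)=\sum_{|k|\le n}\widehat f(k)e(kx),\qquad \cC f=\sup_{n\ge0}|S_nf|.
\]
By the theorems of Carleson \cite{carl} and Hunt \cite{hunt}, $S_nf\to f$ almost everywhere when $f\in L^p$ with $p>1$. Kolmogoroff's example shows that this is false for $p=1$. However, the bad indices are rare at almost every point, as Marcinkiewicz and Zygmund proved \cite[Ch.~13]{zyg}.

\begin{theorem}\label{classical}
If $f\in L^1(\T)$ and $r>0$, then $\frac1N\sum_{n=1}^N|S_nf-f|^r\to0$ almost everywhere.
\end{theorem}

Let $\mathcal E_\gamma$ be the class of continuous nondecreasing functions $\Phi$ on $[0,\infty)$ with $\Phi(0)=0$ and $\Phi(t)=O(\exp(At^\gamma))$ for some $A$. Every power $t^r$ belongs to every $\mathcal E_\gamma$. Rodin \cite{rod90} showed that $t^r$ may be replaced in Theorem~\ref{classical} by any $\Phi\in\mathcal E_1$, and Karagulyan \cite{kar} showed that no faster growth is possible.

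On $\T^d$ one must choose a method of summation. We consider the rectangular partial sums and the Bochner--Riesz means of critical index,
\[
S_{\on}f(x)=\sum_{|k_j|\le n_j}\widehat f(k)e(k\cdot x),\qquad
B_Rf(x)=\sum_{|k|<R}\Big(1-\frac{|k|^2}{R^2}\Big)^{\frac{d-1}2}\widehat f(k)e(k\cdot x).
\]
Both reduce to ordinary partial sums when $d=1$. We write $\E_{\oN}$ for the average over all $\on$ with $1\le n_j\le N_j$, and $\E_N$ when $N_1=\dots=N_d=N$.

Wilson \cite{wil} proved by real-variable methods that for $f\in L^1(\T)$ and $\lambda>0$ there is a set $E$ with $|E|\le1/\lambda$ and
\begin{equation}\label{wilson}
\sup_{N\ge1}\int_{\T\setminus E}\E_N|S_nf|^2\,dx\le C\lambda\|f\|_1^2 .
\end{equation}
He deduced Theorem~\ref{classical} for $r\le2$ along a subsequence of $N$, stated the same results for rectangular sums on $L^1(\T^d)$, and asked about balls and about the full sequence. This leads to three questions for $d\ge2$:
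\begin{itemize}
\item Does Theorem~\ref{classical} hold for $B_R$ on all of $L^1(\T^d)$?
\item For which $f$ does it hold for the averages $\E_N$ of rectangular sums?
\item How fast may $\Phi$ grow in the rectangular case?
\end{itemize}

The first question was raised by Lu \cite{lu}. Stein \cite{stein} had shown that $B_Rf$ itself may diverge almost everywhere for $f\in L^1(\T^d)$. The best earlier result known to us is that of Kim and Seeger \cite{ks}. They obtained strong summability with every power $r$ on the smaller Hardy space $h^1(\T^d)$, for more general Riesz means.

Turning to the other two questions, Gogoladze proved that $\E_{\oN}|S_{\on}f-f|^r\to0$ almost everywhere on $L\log L(\T^2)$ (see \cite{gk}), and Rodin \cite{rod93} studied a tensor $BMO$ property of these sums. Goginava and Karagulyan \cite{gk} reached $\log\Phi(t)=O(\sqrt{t/\log\log t})$ on $L\log L(\T^2)$. They recorded the conjecture that the optimal condition is $\Phi\in\mathcal E_{1/2}$.

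\medskip
Our first theorem answers the first question affirmatively.

\begin{theorem}\label{balls}
Let $d\ge2$ and $f\in L^1(\T^d)$. For almost every $x$ and every $\Phi\in\mathcal E_1$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\Phi\big(|B_Rf(x)-f(x)|\big)\,dR=0 .
\]
Moreover, for each $\lambda>0$ there is a set $E$ with $|E|\le1/\lambda$ such that, for all $2\le p<\infty$,
\begin{equation}\label{mainineq}
\int_{\T^d\setminus E}\ \sup_{T>0}\frac1T\int_0^T|B_Rf(x)|^p\,dR\,dx\le (C_d\,p)^p\lambda^{p-1}\|f\|_1^p .
\end{equation}
\end{theorem}

In contrast with \eqref{wilson}, the supremum in \eqref{mainineq} lies inside the integral, and one set $E$ serves all powers. The index $(d-1)/2$ cannot be lowered; see Section~\ref{conclusion}. For rectangles we prove the following, where Orlicz spaces carry their Luxemburg norms.

\begin{theorem}\label{rectangles}
Let $d\ge2$, and suppose that either
\begin{enumerate}
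\item[(a)] $X=L\log^{d-1}L(\T^d)$ and $0<\gamma<\frac{2}{2d-1}$, or
\item[(b)] $X=L\log^{d}L(\T^d)$ and $\gamma=\frac1{d-1}$.
\end{enumerate}
Let $f\in X$. For almost every $x$ and every $\Phi\in\mathcal E_\gamma$,
\[
\E_{\oN}\,\Phi\big(|S_{\on}f(x)-f(x)|\big)\to0\qquad\text{as }\min_jN_j\to\infty .
\]
Moreover, for each $\lambda>0$ there is a set $E$ with $|E|\le1/\lambda$ such that, for all $2\le p<\infty$,
\[
\int_{\T^d\setminus E}\ \sup_{\oN}\E_{\oN}|S_{\on}f(x)|^p\,dx\le (C_{d,\gamma}\,p^{1/\gamma})^p\lambda^{p-1}\|f\|_X^p .
\]
\end{theorem}

For $d=2$, part (a) allows every $\gamma<2/3$. So the condition conjectured in \cite{gk} is sufficient, but it is not optimal. A Walsh analogue of (b) for $d=2$ appears in \cite{gog}. Both theorems give convergence along a set of density one.

\begin{corollary}\label{density}
If $f\in L^1(\T^d)$, then for almost every $x$ we have $B_Rf(x)\to f(x)$ as $R\to\infty$ through a set of density one. If $f\in L\log^{d-1}L(\T^d)$, then for almost every $x$ we have $S_{\on}f(x)\to f(x)$ as $\min_j n_j\to\infty$ through a set $\Gamma$ with $\E_{\oN}\chi_\Gamma\to1$. Both sets depend on $x$.
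\end{corollary}

The class in Theorem~\ref{rectangles}(a) is exact, even for the averages $\E_N$.

\begin{theorem}\label{failure}
Let $d\ge2$.
\begin{enumerate}
\item[(a)] There is an $f\ge0$, lying in $L\log^\beta L(\T^d)$ for all $0\le\beta<d-1$, such that $\lim_{N\to\infty}\E_N|S_{\on}f|=\infty$ almost everywhere.
\item[(b)] Let $\psi\ge0$ be nondecreasing with $\liminf_{t\to\infty}\psi(t)/\log^{d-1}t=0$. There is an integrable $f\ge0$ with $f\psi(f)\in L^1(\T^d)$ and $\limsup_{N\to\infty}\E_N|S_{\on}f|=\infty$ almost everywhere.
\end{enumerate}
\end{theorem}

By (a), the subsequence statement \cite[Theorem~4]{wil} for $L^1(\T^d)$ is false when $d\ge2$ and $1\le r\le2$. Its proof takes the mass of $\prod_jN^{-1}\min(N^2,|x_j|^{-2})$ outside a cube of side $\ell$ to be $O((N\ell)^{-d})$, whereas this mass is of order $(N\ell)^{-1}$. The threshold in (b) was known for convergence in measure of $S_{\on}f$ and, in two dimensions, for averages with unrestricted $\oN$; see \cite{km,gk}.

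Our main tool is a $d$-dimensional version of an operator of Gabisonia \cite{gab}, in which thin annuli replace intervals. For $d=1$, its weak type bound and its link with $BMO$ are due to Rodin \cite{rod90}, and the resulting bound of order $p$ for the $p$-th means is due to Schipp; see \cite[Lemmas~4 and~5]{gk}. These results already contain the one-dimensional form of \eqref{mainineq}. For rectangles we treat one variable at a time, as in \cite{gk}, using two further estimates: an $L^p$-valued form of Schipp's inequality, and an $L\log L\to L^1$ bound of order $\sqrt p$ in place of $p$.

Section~\ref{annuli} contains the covering lemma and the weak type estimate. Section~\ref{series} bounds the strong means and proves Theorem~\ref{failure}. In Section~\ref{conclusion} we deduce Theorems~\ref{balls} and~\ref{rectangles} and Corollary~\ref{density}.

We do not determine the best exponent $\gamma$ in Theorem~\ref{rectangles}(a). For $d=2$ we show that it lies in $[2/3,1]$, and that the exponent in (b) is sharp. The recent preprint \cite{oai} on convergence in $L\log L(\T)$ asserts a weak $L^1$ bound for $\cC$. Our iteration needs strong $L^1$ bounds, and we do not use that result.

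\section{Calder\'on--Zygmund decompositions and thin annuli}\label{annuli}

Functions and sets on $\T^d$ are regarded as periodic on $\R^d$, with norms and measures taken over one period. Constants, including those implied by $\lesssim$ and $\approx$, depend only on $d$ unless stated otherwise. In particular they never depend on $p$. We write $q=p/(p-1)$, and $M$ is the Hardy--Littlewood maximal operator over all balls centred at $x$. Set
\[
\Omega_m=\Omega_m(x,T)=\{y\in\R^d:\ m\le T|x-y|<m+1\}
\]
and
\[
Gf(x)=Mf(x)+\sup_{T>0}\bigg(\sum_{m\ge1}\Big(\int_{\Omega_m}\frac{|f(y)|}{|x-y|^d}\,dy\Big)^2\bigg)^{1/2}.
\]
By Fatou's lemma the supremum may be restricted to rational $T$. The operator $G$ is sublinear and increases with $|f|$.

The Calder\'on--Zygmund decomposition at height $\lambda>\|f\|_1$ gives a periodic family $\cB$ of disjoint dyadic cubes with $\lambda|Q|<\int_Q|f|\le2^d\lambda|Q|$, outside which $|f|\le\lambda$ almost everywhere. Let $c_Q$ and $\ell_Q$ be the centre and the diameter of $Q$. Then
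\begin{equation}\label{exceptional}
E_\cB:=\bigcup_{Q\in\cB}\{x:|x-c_Q|<2\ell_Q\}\qquad\text{satisfies}\qquad |E_\cB|\lesssim\|f\|_1/\lambda .
\end{equation}
The next lemma uses the fact that small cubes meeting a thin annulus have small total volume.

\begin{lemma}\label{covering}
Let $\cB$ be a periodic family of disjoint dyadic cubes of side at most one. Let $h\ge0$ be in $L^1(\T^d)$, with $\int_Qh\le\lambda|Q|$ for all $Q\in\cB$. Put
\[
a_m(x,T)=\sum_{Q\in\cB}\min(1,T\ell_Q)\int_{Q\cap\Omega_m}\frac{h(y)}{|x-y|^d}\,dy .
\]
For each $2\le p<\infty$ there is a function $W$ with $\|W\|_q\lesssim p\,\lambda^{1/p}\|h\|_1^{1/q}$ such that
\[
\Big(\sum_{m\ge1}a_m(x,T)^q\Big)^{1/q}\le W(x)\qquad\text{for all }x\notin E_\cB,\ T>0 .
\]
\end{lemma}

\begin{proof}
We sort the cubes by the ratio of distance to size, as is usual for rough operators \cite{christ}. For $s\ge1$ let
\[
\cB_s(x)=\{Q\in\cB:2^s\ell_Q\le|x-c_Q|<2^{s+1}\ell_Q\},\qquad
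H_s(x)=\sum_{Q\in\cB_s(x)}(2^s\ell_Q)^{-d}\int_Qh .
\]
A given $Q$ belongs to $\cB_s(x)$ for a set of $x\in\R^d$ of measure $\lesssim(2^s\ell_Q)^d$. Periodicity therefore gives $\|H_s\|_1\lesssim\|h\|_1$.

If $x\notin E_\cB$, the families $\cB_s(x)$ partition $\cB$, and we write $a_m=\sum_sa_{m,s}$ accordingly. For $y\in Q\in\cB_s(x)$ we have $|x-y|\approx2^s\ell_Q$. Hence
\begin{equation}\label{ellone}
\sum_{m\ge1}a_{m,s}\lesssim H_s(x).
\end{equation}
Now fix $m\ge1$, and put $\rho=m/T$ and $\ell=2^{-s}\rho$. Each $Q\in\cB_s(x)$ that meets $\Omega_m$ has $\ell_Q\approx\ell$. These cubes are disjoint and lie in the $C\ell$-neighbourhood of $\Omega_m$. Since $\ell\le\rho$ and $T^{-1}\le\rho$, that neighbourhood has volume $\lesssim\rho^{d-1}(\ell+T^{-1})$. Thus
\begin{equation}\label{ellinfty}
a_{m,s}\lesssim\min(1,T\ell)\,\rho^{-d}\,\lambda\,\rho^{d-1}(\ell+T^{-1})\le 2\lambda\ell/\rho=2^{1-s}\lambda .
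\end{equation}
By \eqref{ellone} and \eqref{ellinfty}, the $\ell^q$ norm of $(a_{m,s})_m$ is $\lesssim(2^{-s}\lambda)^{1/p}H_s(x)^{1/q}$, uniformly in $T$. We may therefore take $W=C\sum_s(2^{-s}\lambda)^{1/p}H_s^{1/q}$. The bound for $\|W\|_q$ follows from Minkowski's inequality and $\sum_s2^{-s/p}\lesssim p$.
\end{proof}

\begin{proposition}\label{weak}
For $f$ on $\T^d$, $d\ge1$, we have $\|Gf\|_\infty\lesssim\|f\|_\infty$ and
\[
|\{Gf>\lambda\}|\lesssim\frac{\|f\|_1}{\lambda}\quad(\lambda>0),\qquad
\|Gf\|_r\lesssim\frac{\|f\|_r}{r-1}\quad(1<r\le2).
\]
\end{proposition}

\begin{proof}
These bounds are classical for $M$, so we consider the second term of $G$. The $L^\infty$ bound follows from $\int_{\Omega_m}|x-y|^{-d}dy\lesssim1/m$.

For the weak type bound we may assume $\lambda>\|f\|_1$. Decompose $f$ at height $\lambda$, and fix $x\notin E_\cB$ and $T>0$. Write $|f|=h_1+h_2$, where $h_2$ is the restriction of $|f|$ to the cubes with $\ell_Q\ge1/T$. Any smaller cube that meets $\Omega_m$ lies in $\Omega_{m-1}\cup\Omega_m\cup\Omega_{m+1}$. Therefore $\int_{\Omega_m}h_1\lesssim\lambda m^{d-1}T^{-d}$, and
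\[
\int_{\Omega_m}\frac{|f(y)|}{|x-y|^d}\,dy\lesssim\frac\lambda m+a_m(x,T),
\]
where $a_m$ is formed with $h=|f|$. By Lemma~\ref{covering} with $p=2$, the second term of $Gf$ is $\lesssim\lambda+W$ off $E_\cB$, where $\|W\|_2^2\lesssim\lambda\|f\|_1$. Chebyshev's inequality and \eqref{exceptional} give the weak type bound. Marcinkiewicz interpolation gives the $L^r$ bound.
\end{proof}

To connect $G$ with strong means, define for $u\in L^1(\R)$
\[
[u]_{T,q}=\bigg(\sum_{m\ge1}\Big(\int_{m\le T|t|<m+1}|u(t)|\,dt\Big)^q\bigg)^{1/q}.
\]
The following two inequalities are known, and we include their short proofs. The first is a local Hausdorff--Young inequality. The second rests on C.~Fefferman's criterion for a Fourier transform to lie in $BMO$; see \cite{ss,rod90}.

\begin{lemma}\label{fourier}
Let $u\in L^1(\R)$ vanish on $(-1/T,1/T)$, let $I$ be an interval of length $T$, and let $2\le p<\infty$. Then
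\begin{align}
\Big(\frac1T\int_I|\widehat u|^p\Big)^{1/p}&\lesssim[u]_{T,q},\label{hy}\\
\Big(\frac1T\int_I|\widehat u|^p\Big)^{1/p}&\lesssim p\,\sup_{S>0}[u]_{S,2}.\label{jn}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{hy}, dilate and modulate so that $T=1$ and $I=[0,1]$. Then
\[
\widehat u(\xi)=\sum_{k\ge0}\frac{(-2\pi i\xi)^k}{k!}\sum_{m\in\mathbb Z}e(-m\xi)\int_0^1t^ku(m+t)\,dt .
\]
By the Hausdorff--Young inequality, each inner sum has $L^p[0,1]$ norm at most $[u]_{1,q}$. This proves \eqref{hy} with constant $e^{2\pi}$.

For \eqref{jn}, let $K=\sup_S[u]_{S,2}$, and let $J$ be any interval, of length $S$ say. Write $u=u_0+u_1$ with $u_0=u\chi_{\{|t|<1/S\}}$. The integral of $|u|$ over any set $\{\delta\le|t|<2\delta\}$ is at most $K$. So the oscillation of $\widehat{u_0}$ on $J$ is at most
\[
2\pi S\int_{|t|<1/S}|t\,u(t)|\,dt\le2\pi\sum_{j\ge0}2^{-j}K .
\]
By \eqref{hy} with $p=2$, the mean of $|\widehat{u_1}|$ on $J$ is $\lesssim K$. Hence $\|\widehat u\|_{BMO}\lesssim K$. The mean of $|\widehat u|$ on $I$ is also $\lesssim K$, by \eqref{hy}. The John--Nirenberg inequality now gives \eqref{jn}.
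\end{proof}

\section{Fourier Series}\label{series}

We begin on $\T$. Let $D_n(t)=\sin((2n+1)\pi t)/\sin(\pi t)$ be the Dirichlet kernel, and let $k_\xi(t)=\sin(2\pi\xi t)/(\pi t)$. Comparing numerators and denominators gives
\begin{equation}\label{dirichlet}
|D_n(t)-k_\xi(t)|\lesssim1\qquad\text{for }|t|\le5/8,\quad n-1\le\xi\le n .
\end{equation}
This turns averages over $1\le n\le N$ into averages over $0\le\xi\le N$.

The next proposition extends Schipp's inequality to $L^p$-valued functions with no loss in $p$. The proof uses the Hardy--Littlewood majorant argument for even exponents.

\begin{proposition}\label{vector}
Let $p\ge2$ be an even integer and let $(f_\omega)$ be a finite family in $L^1(\T)$. Write $\E_\omega$ for the average over $\omega$, and put $g=(\E_\omega|f_\omega|^p)^{1/p}$. Then for all $x$ and $N$,
\[
\big(\E_N\E_\omega|S_nf_\omega(x)|^p\big)^{1/p}\lesssim p\,Gg(x).
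\]
\end{proposition}

\begin{proof}
For $1/N\le|t|\le1/2$ put $u_\omega(t)=f_\omega(x-t)/t$ and $v(t)=g(x-t)/|t|$, and let both vanish elsewhere. By \eqref{dirichlet}, for $1\le n\le N$ and $\xi\in[n-1,n]$,
\[
|S_nf_\omega(x)|\lesssim|\widehat{u_\omega}(\xi)|+|\widehat{u_\omega}(-\xi)|+N\int_{|t|<1/N}|f_\omega(x-t)|\,dt+\|f_\omega\|_1 .
\]
By Minkowski's inequality, the last two terms have $p$-th mean in $\omega$ at most $CMg(x)$.

Let $p=2k$ and $w(\xi)=(1-|\xi|/2N)_+$, so that $\widehat w\ge0$. We have
\[
\int w\,|\widehat{u_\omega}|^p=\int_{\R^{2k}}\widehat w\Big(\sum_{i=1}^k(t_i-t_{k+i})\Big)\prod_{i=1}^ku_\omega(t_i)\overline{u_\omega(t_{k+i})}\,dt ,
\]
and the same identity holds for $v$. H\"older's inequality gives $\E_\omega\prod_{i=1}^{2k}|u_\omega(t_i)|\le\prod_{i=1}^{2k}v(t_i)$. Consequently
\[
\frac12\,\E_\omega\int_{-N}^N|\widehat{u_\omega}|^p\le\E_\omega\int w\,|\widehat{u_\omega}|^p\le\int w\,|\widehat v|^p\le\int_{-2N}^{2N}|\widehat v|^p .
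\]
Since $[v]_{S,2}\le Gg(x)$ for all $S$, \eqref{jn} bounds the last integral by $4N(Cp\,Gg(x))^p$.
\end{proof}

\subsection{Dependence on the power}

For $f\in L^1(\T)$ define
\[
\cA_pf=\sup_{N\ge1}(\E_N|S_nf|^p)^{1/p},\qquad \cA_\infty f=\cC f .
\]
Proposition~\ref{vector} bounds $\cA_pf$ pointwise with a factor $p$. We now show that an integrated bound costs only $\sqrt p$. We use the $L^2$ boundedness of $\cC$ and Hunt's inequality \cite{hunt}: for measurable $F\subset\T$,
\begin{equation}\label{huntineq}
|\{\cC\chi_F>t\}|\le\Big(\frac{C}{r-1}\Big)^r\,t^{-r}|F|\qquad(1<r\le2,\ t>0).
\end{equation}
Recall that $\|(\phi-\lambda)_+\|_1=\int_\lambda^\infty|\{\phi>t\}|\,dt$.

\begin{lemma}\label{carleson}
If $|g|\le\Lambda$ on $\T$ and $\kappa\ge1$, then $\|(\cC g-e^{-\kappa}\Lambda)_+\|_1\lesssim\kappa^2\|g\|_1$.
\end{lemma}

\begin{proof}
Take $\Lambda=1$. By \eqref{huntineq} with $r=1+1/\kappa$, we have $|\{4\cC\chi_F>t\}|\lesssim\kappa|F|/t$ for $e^{-\kappa}\le t\le1$. With $r=2$ we get the bound $C|F|/t^2$ for $t\ge1$. Integrating in $t$ gives $\|(4\cC\chi_F-e^{-\kappa})_+\|_1\lesssim\kappa^2|F|$.

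Now write $g=\sum_{k=0}^3i^kg_k$ with $0\le g_k\le|g|$, so that $g=\frac14\sum_k\int_0^14i^k\chi_{\{g_k>\tau\}}\,d\tau$. The lemma follows from the convexity of $g\mapsto(\cC g-e^{-\kappa})_+$.
\end{proof}

\begin{proposition}\label{squareroot}
If $|f|\le\Lambda_0$ on $\T$, $\kappa\ge1$ and $2\le p\le\infty$, then
\[
\|(\cA_pf-e^{-\kappa}\Lambda_0)_+\|_1\lesssim\kappa\min(\kappa,\sqrt p)\,\|f\|_1 .
\]
\end{proposition}

\begin{proof}
Since $\cA_pf\le\cC f$, Lemma~\ref{carleson} settles the case $\kappa\le\sqrt p$. It also gives $\|(\cA_pf-\Lambda_0)_+\|_1\lesssim\|f\|_1$. If $\kappa>\sqrt p$, then $[e^{-\kappa}\Lambda_0,\Lambda_0]$ is covered by at most $2\kappa/\sqrt p$ intervals of the form $[\lambda,e^{\sqrt p}\lambda]$. So it suffices to prove the following.

\medskip
\noindent{\bf Claim:} If $2\le p<\infty$, $\lambda>0$ and $\Lambda=e^{\sqrt p}\lambda$, then $\int_\lambda^\Lambda|\{\cA_pf>t\}|\,dt\lesssim p\|f\|_1$.
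\medskip

This is trivial if $\Lambda\le\|f\|_1$. Otherwise decompose $f$ at the upper height $\Lambda$. Write $f=g+b$, where $b=\sum_{I\in\cB}b_I$ and $b_I=(f-|I|^{-1}\int_If)\chi_I$. Then $|g|\le2\Lambda$ and $\|g\|_1\le\|f\|_1$. The function
\[
h=|b|+\sum_{I\in\cB}|I|^{-1}\|b_I\|_1\chi_I
\]
satisfies $\int_Ih\le8\Lambda|I|$ and $\|h\|_1\le4\|f\|_1$. Let $a_m$ and $W$ be given by Lemma~\ref{covering} for this $h$, with $8\Lambda$ in place of $\lambda$.

Fix $x\notin E_\cB$ and $N$. From each class of integer translates in $\cB$ choose one interval $I$ with $|x-c_I|\le1/2$. Until \eqref{badpart}, sums run over these intervals. Since $|x-c_I|\ge2|I|$, we have $|x-y|\le5/8$ on $I$. So for $1\le n\le N$ and $\xi\in[n-1,n]$, \eqref{dirichlet} gives
\[
S_nb(x)=\sum_I\int b_I(x-t)k_\xi(t)\,dt+O(\|f\|_1).
\]
When $|I|<1/N$ we integrate by parts. The primitive $\beta_I(y)=\int_{-\infty}^yb_I$ vanishes off $I$ and satisfies $|\beta_I|\le\|b_I\|_1$. With $\beta=\sum_{|I|<1/N}\beta_I$, these intervals contribute
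\[
\int\beta(x-t)k_\xi'(t)\,dt,\qquad\text{where}\quad k'_\xi(t)=\frac{2\xi\cos2\pi\xi t}{t}-\frac{\sin2\pi\xi t}{\pi t^2}.
\]
For $|t|<1/N$ we have $|k'_\xi(t)|\lesssim N^2\le t^{-2}$. That part of the integral is therefore bounded by a constant times the Marcinkiewicz function
\[
V(x)=\sum_{J\in\cB}\frac{|J|\,\|b_J\|_1}{|x-c_J|^2},\qquad\text{for which}\quad\int_{\T\setminus E_\cB}V\lesssim\|f\|_1 .
\]
Here $J$ runs over all of $\cB$. What remains of $S_nb(x)$ is a linear combination of the six quantities $\widehat{u_i}(\pm\xi)$, where for $|t|\ge1/N$
\[
u_1(t)=\frac1t\sum_{|I|\ge1/N}b_I(x-t),\qquad u_2(t)=\frac{N\beta(x-t)}t,\qquad u_3(t)=\frac{\beta(x-t)}{t^2},
\]
and $u_i(t)=0$ for $|t|<1/N$. The coefficients are bounded because $\xi\le N$. Nothing is lost by truncating $u_1$, since the long intervals are at distance more than $1/N$ from $x$.

On a short interval $N|\beta_I|\le N|I|\,h$, and on a long one $|b_I|\le h$. Hence the integral of $|u_i|$ over $\{m\le N|t|<m+1\}$ is at most $a_m(x,N)$, and $[u_i]_{N,q}\le W(x)$. Applying \eqref{hy} and taking the supremum over $N$, we obtain
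\begin{equation}\label{badpart}
\cA_pf\le\cC g+C(W+V+\|f\|_1)\qquad\text{off }E_\cB .
\end{equation}
It follows that
\[
\int_\lambda^\Lambda|\{\cA_pf>t\}|\,dt\le\Lambda|E_\cB|+\|(\cC g-\tfrac\lambda2)_+\|_1+\|(CW-\tfrac\lambda2)_+\|_1+C\|f\|_1 .
\]
The first term is $\lesssim\|f\|_1$ by \eqref{exceptional}. The second is $\lesssim p\|f\|_1$ by Lemma~\ref{carleson} with $\kappa=\sqrt p+\log4$. Since $q-1=q/p=1/(p-1)$, the third is at most
\[
(\lambda/2)^{1-q}\|CW\|_q^q\lesssim p^q(\Lambda/\lambda)^{q-1}\|f\|_1=p\,\big(pe^{\sqrt p}\big)^{1/(p-1)}\|f\|_1\lesssim p\|f\|_1 .
\]
This proves the claim.
\end{proof}

\subsection{Balls}

\begin{proposition}\label{ballbound}
Let $d\ge2$ and $f\in L^1(\T^d)$. For all $x$, all $T>0$ and all $2\le p<\infty$,
\[
\Big(\frac1T\int_0^T|B_Rf(x)|^p\,dR\Big)^{1/p}\lesssim p\,Gf(x).
\]
\end{proposition}

\begin{proof}
Let $\varphi(\xi)=(1-|\xi|^2)_+^{(d-1)/2}$. Its inverse Fourier transform is $K(y)=c_d|y|^{1/2-d}J_{d-1/2}(2\pi|y|)$. This function is bounded, and the asymptotics of Bessel functions \cite[Ch.~IV]{sw} give a constant $\alpha\in\mathbb C$ with
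\begin{equation}\label{bessel}
K(y)=\frac{\alpha\,e(|y|)+\overline\alpha\,e(-|y|)}{|y|^d}+O(|y|^{-d-1}),\qquad|y|\ge1/2 .
\end{equation}
Since $K$ is not integrable, we insert a Gaussian. Fix $x$, and for $\varepsilon>0$ put
\[
F_\varepsilon(y)=f(x-y)e^{-\pi\varepsilon^2|y|^2},\qquad B_R^\varepsilon=\int_{\R^d}R^dK(Ry)F_\varepsilon(y)\,dy .
\]
The Schwartz function $R^dK(Ry)e^{-\pi\varepsilon^2|y|^2}$ has Fourier transform $\varphi_{R,\varepsilon}=\varphi(\cdot/R)*\varepsilon^{-d}e^{-\pi|\cdot|^2/\varepsilon^2}$. Thus $B_R^\varepsilon=\sum_k\varphi_{R,\varepsilon}(k)\widehat f(k)e(k\cdot x)$. As $\varphi$ is continuous with compact support and $\widehat f$ is bounded, $B_R^\varepsilon\to B_Rf(x)$ when $\varepsilon\to0$.

Let $T/2\le R\le T$. The region $|y|<1/T$ contributes $O(Mf(x))$ to $B^\varepsilon_R$. On $|y|\ge1/T$, the error in \eqref{bessel} contributes at most
\[
\frac CT\int_{|y|\ge1/T}|f(x-y)|\,|y|^{-d-1}dy\lesssim Mf(x).
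\]
Define $u(t)=t^{-1}\int_{S^{d-1}}F_\varepsilon(t\theta)\,d\theta$ for $t\ge1/T$, and $u(t)=0$ otherwise. Then $u\in L^1(\R)$, and polar coordinates give
\[
B_R^\varepsilon=\alpha\,\widehat u(-R)+\overline\alpha\,\widehat u(R)+O(Mf(x)),\qquad\sup_{S>0}[u]_{S,2}\le Gf(x).
\]
By \eqref{jn} and Fatou's lemma, $\int_{T/2}^T|B_Rf(x)|^p\,dR\le T(Cp\,Gf(x))^p$. Apply this with $2^{-j}T$ in place of $T$ and sum over $j\ge0$.
\end{proof}

\subsection{Rectangles}

\begin{proposition}\label{rectbound}
Let $X$ and $\gamma$ be as in Theorem~\ref{rectangles}. For each $f\in X$ there is a function $f^\sharp$ with $|\{f^\sharp>t\}|\le C_{d,\gamma}\|f\|_X/t$ for all $t>0$ such that, almost everywhere,
\[
\big(\E_{\oN}|S_{\on}f(x)|^p\big)^{1/p}\le p^{1/\gamma}f^\sharp(x)\qquad\text{for all }\oN\text{ and }2\le p<\infty .
\]
\end{proposition}

\begin{proof}
A superscript $(i)$ indicates a one-dimensional operator acting in the variable $x_i$. Put
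\[
U_pf=G^{(2)}\cdots G^{(d-1)}\cA_p^{(d)}f ,
\]
which means $\cA_p^{(2)}f$ when $d=2$. Let $p$ be even and fix $\oN$. For $0\le i\le d-1$, let $g_i$ be the $p$-th mean of $|S^{(i+1)}_{n_{i+1}}\cdots S^{(d)}_{n_d}f|$ over $n_{i+1},\dots,n_d$. Then $g_{d-1}\le\cA_p^{(d)}f$. For $1\le i\le d-1$, Proposition~\ref{vector} with $\omega=(n_{i+1},\dots,n_d)$ gives $g_{i-1}\lesssim p\,G^{(i)}g_i$. Hence, almost everywhere,
\begin{equation}\label{iterated}
\big(\E_{\oN}|S_{\on}f|^p\big)^{1/p}=g_0\lesssim p^{d-1}G^{(1)}U_pf .
\end{equation}

Next we estimate $\|U_pf\|_1$ for $2\le p\le\infty$ by Yano's extrapolation argument \cite[Ch.~12]{zyg}. Write $f=\sum_{j\ge1}f_j$, where $f_1=f\chi_{\{|f|\le e\}}$ and $f_j=f\chi_{\{e^{j-1}<|f|\le e^j\}}$ for $j\ge2$. Let $\phi_j=(\cA_p^{(d)}f_j-e^{-j})_+$. Proposition~\ref{squareroot} with $\kappa=2j$, and the $L^2$ bound for $\cC$, give
\[
\|\phi_j\|_1\lesssim j\min(j,\sqrt p)\|f_j\|_1,\qquad\|\phi_j\|_2\lesssim e^j .
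\]
Take $r=1+1/j$ and $\theta=2/(j+1)$. By H\"older's inequality and $e^{2j\theta}\le e^4$,
\[
\|\phi_j\|_r\le\|\phi_j\|_1^{1-\theta}\|\phi_j\|_2^\theta\le e^4\big(\|\phi_j\|_1+e^{-2j}\|\phi_j\|_2\big).
\]
Since $\cA_p^{(d)}f_j\le\phi_j+e^{-j}$, applying Proposition~\ref{weak} $d-2$ times yields
\[
\|U_pf_j\|_1\le\|U_pf_j\|_r\lesssim j^{d-2}\big(j\min(j,\sqrt p)\|f_j\|_1+e^{-j}\big).
\]
Now $U_pf\le\sum_jU_pf_j$. Summing in $j$ for $f$ of norm one, and then using homogeneity, we get
\begin{equation}\label{Ubounds}
\|U_pf\|_1\lesssim\sqrt p\,\|f\|_{L\log^{d-1}L},\qquad\|U_\infty f\|_1\lesssim\|f\|_{L\log^dL}.
\end{equation}

In case (a) let $F=\sum_{k\ge1}2^{-k(1/\gamma-d+1)}U_{2^k}f$, and note that $1/\gamma-d+1>1/2$. In case (b) let $F=U_\infty f$. In both cases \eqref{Ubounds} gives $\|F\|_1\le C_{d,\gamma}\|f\|_X$. For $p=2^k$, the left side of \eqref{iterated} is $\lesssim p^{1/\gamma}G^{(1)}F$. Since $p$-th means increase with $p$, we may take $f^\sharp=C_{d,\gamma}G^{(1)}F$ for all $p\ge2$. The weak type bound for $f^\sharp$ follows from Proposition~\ref{weak} and Fubini's theorem.
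\end{proof}

\subsection{Divergence on larger classes}

For a nonnegative function, the strong means detect mass that lies near the coordinate hyperplanes through $x$.

\begin{lemma}\label{lower}
Let $0\le f\in L^1(\T^d)$ and $z\in[0,1)^d$. Let $Q$ be the cube of side $1/N$ centred at $x-z$. Then
\[
\int_Qf\lesssim\prod_{j=1}^d\Big(z_j+\frac1N\Big)\cdot\frac1{N^d}\sum_{0\le n_1,\dots,n_d<N}|S_{\on}f(x)| .
\]
\end{lemma}

\begin{proof}
The Fej\'er kernel $F_N(t)=\sum_k(1-|k|/N)_+e(kt)$ is nonnegative, and $F_N\gtrsim N$ for $|t|\le1/(2N)$. Put $w_j(t)=F_N(t-z_j)+F_N(t+z_j)$. Then $\widehat{w_j}(k)=2(1-|k|/N)_+\cos2\pi kz_j$ is even in $k$, so
\[
w_j=\sum_{n=0}^{N-1}\big(\widehat{w_j}(n)-\widehat{w_j}(n+1)\big)D_n .
\]
These coefficients are $O(z_j+1/N)$. Hence the convolution of $f$ with $w_1\otimes\dots\otimes w_d$ at $x$ is $\lesssim\prod_j(z_j+1/N)\sum|S_{\on}f(x)|$. By positivity it is also $\gtrsim N^d\int_Qf$.
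\end{proof}

\begin{proof}[Proof of Theorem~\ref{failure}]
Let $0<t_m\le2^{-2^m}$ be numbers to be chosen, and put $L_m=\log(1/t_m)$. The set
\[
H_m=\{z\in[0,1)^d:z_1\cdots z_d\le t_m\}
\]
has measure $t_m\sum_{i=0}^{d-1}L_m^i/i!\gtrsim t_mL_m^{d-1}$. Let $K_m=\lceil m/|H_m|\rceil$. Then $K_m$ independent uniform translates of $H_m$ leave uncovered a subset of $\T^d$ of expected measure $(1-|H_m|)^{K_m}\le e^{-m}$. So there is a set $Y_m$ of at most $K_m$ points with $|\T^d\setminus(Y_m+H_m)|\le e^{-m}$. By the Borel--Cantelli lemma, almost every $x$ lies in $Y_m+H_m$ for all large $m$.

Let $Z_m$ be the union of the cubes of side $t_m^2$ centred at the points of $Y_m$. Set
\[
h_m=m\,t_m^{1-2d},\qquad f=\sup_{m\ge1}h_m\chi_{Z_m}.
\]
Then $\log h_m\approx L_m$ and $h_m|Z_m|\le K_mmt_m\lesssim m^2L_m^{1-d}$. Thus $f\in L^1$, almost every point lies in only finitely many $Z_m$, and for any nondecreasing $\psi\ge0$,
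\begin{equation}\label{orlicz}
\int f\psi(f)\lesssim\sum_{m\ge1}m^2\frac{\psi(h_m)}{\log^{d-1}h_m}.
\end{equation}

Suppose that $x=y+z$ with $y\in Y_m$ and $z\in H_m$, and that $t_m^{-1}\le N\le t_m^{-2}$. The integral of $f$ over the cube of side $1/N$ centred at $y$ is at least $mt_m$. Also $\prod_j(z_j+1/N)\le t_m+2^d/N\lesssim t_m$. By Lemma~\ref{lower},
\begin{equation}\label{large}
N^{-d}\sum_{0\le n_1,\dots,n_d<N}|S_{\on}f(x)|\gtrsim m .
\end{equation}
Let $P_N(x)$ be the part of the left side in which some $n_j=0$. The Lebesgue constants give $\|P_N\|_1\lesssim N^{-1}\log^d(2N)\|f\|_1$, so $\sum_lP_{2^l}<\infty$ almost everywhere. As $P_N\le2^dP_{2^l}$ for $2^{l-1}<N\le2^l$, we get $P_N\to0$ almost everywhere. So for almost every $x$ and all large $m$, \eqref{large} gives
\[
\E_N|S_{\on}f(x)|\gtrsim m\qquad\text{whenever }t_m^{-1}\le N\le t_m^{-2}.
\]

For (a), take $t_m=2^{-2^m}$. These ranges then cover all $N\ge4$, and \eqref{orlicz} is finite for $\psi(t)=\log^\beta(e+t)$ with $\beta<d-1$. For (b), use the hypothesis on $\psi$ to choose $t_m$ so that $\psi(h_m)\le2^{-m}\log^{d-1}h_m$.
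\end{proof}

\section{Conclusion}\label{conclusion}

The two convergence theorems now follow from a single density argument.

\begin{proof}[Proof of Theorems~\ref{balls} and~\ref{rectangles}]
For balls, let $X=L^1$ and $\gamma=1$. Let $\Sigma f(x)$ denote the function $R\mapsto B_Rf(x)$, and let $\mu_\tau$ be normalized Lebesgue measure on $[0,\tau]$. For rectangles, let $\Sigma f(x)$ denote $\on\mapsto S_{\on}f(x)$, and let $\mu_\tau$, with $\tau=\oN$, be the probability measure defining $\E_{\oN}$. In this case $\tau\to\infty$ means $\min_jN_j\to\infty$. In both cases, Propositions~\ref{weak}, \ref{ballbound} and~\ref{rectbound} provide $f^\sharp$ such that, for all $p\ge2$,
\[
\sup_\tau\|\Sigma f(x)\|_{L^p(\mu_\tau)}\le p^{1/\gamma}f^\sharp(x),\qquad|\{f^\sharp>t\}|\le C_0\|f\|_X/t .
\]

The set $E=\{f^\sharp>C_0\lambda\|f\|_X\}$ has measure at most $1/\lambda$, and
\[
\int_{\T^d\setminus E}(f^\sharp)^p\le\int_0^{C_0\lambda\|f\|_X}pt^{p-2}C_0\|f\|_X\,dt\le2C_0^p\lambda^{p-1}\|f\|_X^p .
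\]
This proves both integral inequalities.

For convergence, put
\[
\Theta_\tau f(x)=\sup_{p\ge2}p^{-1/\gamma}\|\Sigma f(x)-f(x)\|_{L^p(\mu_\tau)} .
\]
If $P$ is a trigonometric polynomial, then $\Sigma P(x)-P(x)$ is bounded, and its $L^p(\mu_\tau)$ norm tends to zero for each fixed $p$. Because $p^{-1/\gamma}\to0$, this gives $\Theta_\tau P(x)\to0$. Therefore
\[
\limsup_{\tau\to\infty}\Theta_\tau f\le(f-P)^\sharp+|f-P|\qquad\text{almost everywhere.}
\]
Trigonometric polynomials are dense in $X$, so the right side can be made arbitrarily small in measure. Thus $\Theta_\tau f(x)\to0$ for almost every $x$.

Fix such an $x$, and write $Z=|\Sigma f(x)-f(x)|$ and $\theta=\Theta_\tau f(x)$. Since $\gamma\le1$, for every integer $k\ge1$ we have $\int Z^{\gamma k}d\mu_\tau\le\|Z\|_{L^{2k}(\mu_\tau)}^{\gamma k}\le(2k\theta^\gamma)^k$. Using $k^k\le e^kk!$, we find for every $A>0$ that
\[
\int\big(\exp(AZ^\gamma)-1\big)\,d\mu_\tau\le\sum_{k\ge1}(2eA\theta^\gamma)^k\longrightarrow0 .
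\]
Finally, given $\Phi\in\mathcal E_\gamma$ and $\varepsilon>0$, there are $A$ and $C_\varepsilon$ with $\Phi(t)\le\varepsilon+C_\varepsilon(\exp(At^\gamma)-1)$ for all $t\ge0$. Hence $\int\Phi(Z)\,d\mu_\tau\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{density}]
For almost every $x$, the quantity
\[
\eta(k)=\sup_{\min_jN_j\ge k}\E_{\oN}|S_{\on}f(x)-f(x)|
\]
is finite and decreases to zero. Let $\Gamma$ be the set of $\on$ with $|S_{\on}f(x)-f(x)|\le\eta(\min_jn_j)^{1/2}$. The sums converge to $f(x)$ through $\Gamma$. If $n_j\le N_j$ for all $j$, then $\eta(\min_jn_j)\ge\eta(\min_jN_j)$. So Chebyshev's inequality gives $1-\E_{\oN}\chi_\Gamma\le\eta(\min_jN_j)^{1/2}\to0$.

For balls, argue in the same way with $\eta(R)=\sup_{T\ge R}\frac1T\int_0^T|B_sf(x)-f(x)|\,ds$ and $\Gamma=\{R:|B_Rf(x)-f(x)|\le\eta(R)^{1/2}\}$.
\end{proof}

We end with the two sharpness statements made in the introduction.

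\medskip
\noindent{\bf Remark on the index.} Let $B_R^{(\delta)}$ denote the Bochner--Riesz means of index $0\le\delta<(d-1)/2$, and put $\varepsilon=(d-1)/2-\delta$. The beta integral gives
\[
B_Tf-f=\int_0^1w(t)\big(B^{(\delta)}_{tT}f-f\big)\,dt,\qquad w(t)=c\,(1-t^2)^{\varepsilon-1}t^{2\delta+1},\qquad\int_0^1w=1 .
\]
Here $w\in L^q[0,1]$ for some $q>1$. If Theorem~\ref{balls} held for $B^{(\delta)}_R$, H\"older's inequality would give $B_Tf\to f$ almost everywhere for all $f\in L^1(\T^d)$. This contradicts Stein's example \cite{stein}.

\medskip
\noindent{\bf Remark on the exponent.} For $d=2$, no $\gamma>1$ is admissible in Theorem~\ref{rectangles}, even for bounded functions. Let $f_\nu(x)=e(\nu x_1x_2)$ on $[0,1)^2$. Fefferman \cite{fef} showed that there is a square $Q$ on which $\max_{1\le n_1,n_2\le\nu}|S_{\on}f_\nu|\gtrsim\log\nu$ for all large $\nu$. Take $\nu_k=2^{2^k}$ and $f=\sum_k\pm k^{-2}f_{\nu_k}$ with independent random signs.

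Fix $x\in Q$ and a large $k$. Conditioning on all signs but the $k$-th shows that $\max_{1\le n_1,n_2\le\nu_k}|S_{\on}f(x)|\gtrsim k^{-2}2^k$ with probability at least $1/2$. By Fatou's lemma and Fubini's theorem, for some choice of signs this holds for infinitely many $k$ at every point of a set of positive measure. A single term has weight $\nu_k^{-2}=2^{-2^{k+1}}$ in $\E_{\nu_k}$. So on that set $\E_{\nu_k}\exp(|S_{\on}f-f|^\gamma)$ is unbounded for every $\gamma>1$.

\begin{thebibliography}{99}

\bibitem{carl} L.~Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. \textbf{116} (1966), 135--157.

\bibitem{christ} M.~Christ, \emph{Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. \textbf{128} (1988), 19--42.

\bibitem{fef} C.~Fefferman, \emph{On the divergence of multiple Fourier series}, Bull. Amer. Math. Soc. \textbf{77} (1971), 191--195.

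\bibitem{gab} O.~D.~Gabisonia, \emph{Points of strong summability of Fourier series}, Mat. Zametki \textbf{14} (1973), 615--626.

\bibitem{gog} U.~Goginava, \emph{Almost everywhere strong summability of Fej\'er means of rectangular partial sums of two-dimensional Walsh--Fourier series}, arXiv:1609.01640.

\bibitem{gk} U.~Goginava and G.~Karagulyan, \emph{On almost everywhere exponential summability of rectangular partial sums of double trigonometric Fourier series}, arXiv:1701.08710.

\bibitem{hunt} R.~A.~Hunt, \emph{On the convergence of Fourier series}, Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968, pp.~235--255.

\bibitem{kar} G.~A.~Karagulyan, \emph{Everywhere divergent $\Phi$-means of Fourier series}, Math. Notes \textbf{80} (2006), 47--56.

\bibitem{km} G.~A.~Karagulyan and H.~Mkoyan, \emph{An exponential estimate for the square partial sums of multiple Fourier series}, arXiv:1802.00956.

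\bibitem{ks} J.~Kim and A.~Seeger, \emph{Riesz means of Fourier series and integrals: strong summability at the critical index}, Trans. Amer. Math. Soc. \textbf{372} (2019), 2959--2999.

\bibitem{lu} S.~Lu, \emph{Conjectures and problems on Bochner--Riesz means}, Front. Math. China \textbf{8} (2013), 1237--1251.

\bibitem{oai} OpenAI, \emph{Almost-everywhere Fourier convergence in $L\log L$}, preprint, September 2026, github.com/openai/math.

\bibitem{rod90} V.~A.~Rodin, \emph{The space BMO and strong means of Fourier series}, Anal. Math. \textbf{16} (1990), 291--302.

\bibitem{rod93} V.~A.~Rodin, \emph{The tensor BMO-property of the sequence of partial sums of a multiple Fourier series}, Mat. Sb. \textbf{184} (1993), no.~10, 91--106.

\bibitem{ss} W.~T.~Sledd and D.~A.~Stegenga, \emph{An $H^1$ multiplier theorem}, Ark. Mat. \textbf{19} (1981), 265--270.

\bibitem{stein} E.~M.~Stein, \emph{On certain exponential sums arising in multiple Fourier series}, Ann. of Math. \textbf{73} (1961), 87--109.

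\bibitem{sw} E.~M.~Stein and G.~Weiss, \emph{Introduction to Fourier Analysis on Euclidean Spaces}, Princeton Univ. Press, 1971.

\bibitem{wil} B.~Wilson, \emph{On almost everywhere convergence of strong arithmetic means of Fourier series}, arXiv:1304.3512. Our comments refer to this version.

\bibitem{zyg} A.~Zygmund, \emph{Trigonometric Series}, 2nd ed., vols.~1 and~2, Cambridge Univ. Press, 1959.

\end{thebibliography}

\end{document}
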